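# The complex group algebra of a finite group does not determine solvability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there exist a solvable finite group and a nonsolvable finite group with the same irreducible character degrees, counted with multiplicity. The main tool is a criterion for a rational function to be a quotient of representation zeta functions of solvable groups.

## 1. Introduction

All groups are finite. The algebra $\mathbb CG$, the multiset of irreducible character degrees of $G$, and the function $\zeta_G(s)=\sum_\chi\chi(1)^{-s}$ determine one another. Brauer's Problems 1 and 2 [3] ask which algebras arise as $\mathbb CG$, and when two groups give the same algebra. A central open case is the following.

> If $\mathbb CG\cong\mathbb CH$ and $H$ is solvable, must $G$ be solvable?

The question is highlighted in [9, Chapter 7] and [7, §2], and is listed as open in the August 2026 survey [12, end of §3].

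**Previous results.** The algebra $\mathbb CG$ detects nilpotency and normal $p$-complements (Isaacs [5]), but not supersolvability (Hawkes [4]). It determines $G$ when $G$ is simple (Tong-Viet) or quasisimple (Bessenrodt, Nguyen, Olsson and Tong-Viet); see [12] for references. It need not determine an almost simple group (Bian and Yang [2]). The closest result on solvability is Navarro's [8]: the *set* of degrees, without multiplicities, does not detect it. Piwek [11] answered negatively the analogous question for the multiset of element orders.

**Theorem A.** *There exist a nonsolvable group $G$ and a solvable group $H$ with $\mathbb CG\cong\mathbb CH$. The only nonabelian composition factor of $G$ is $A_5$. In particular, the complex group algebra does not detect $p$-solvability for $p=2,3,5$.*

We also obtain a result on Brauer's Problem 1 up to direct factors.

**Theorem B.** *Let $F\in\mathbb Z[x]$ with $F(0)=1$. There are solvable groups $A,B$, all of whose character degrees are powers of $2$, with $F(2^{2-s})\zeta_A(s)=\zeta_B(s)$ if and only if $F$ has no positive real root.*

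**Method.** Bartholdi and de la Harpe [1] used Clifford theory to turn a group extension into an algebraic operation on zeta functions, and then iterated that operation. We do the same with extensions by $2$-groups, keeping track of the characters fixed by a sign character. As in [11], we then seek a multiplicative relation between one nonsolvable group and many solvable ones. The word "coin" below is borrowed from the theory of Bernoulli factories [6].

Sections 2–5 develop the criterion, and Sections 6–8 apply it to an explicit group. We do not estimate the orders of the groups in Theorem A. Apart from small calculations, the only numerical input is the primality of three integers and the identities (7).

## 2. Clifford theory and coins

We consider only groups whose character degrees have the form $n=2^a3^b5^c$. Put $[n]=x^ay^bz^c$ and
$$P(G)=\sum_{\chi\in\operatorname{Irr}(G)}\chi(1)^2[\chi(1)].$$
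This polynomial determines $\mathbb CG$, and $P(G\times H)=P(G)P(H)$.

Let $\Sigma\le\mathbb Q(x,y,z)^\times$ be the group of all quotients $P(B)/P(A)$ with $A,B$ solvable. It contains the positive rationals. To prove Theorem A, we must find a suitable nonsolvable $G$ with $P(G)\in\Sigma$.

For a finite $\Gamma$-module $V$, we write $V\rtimes\Gamma$ for the split extension of $\Gamma$ whose abelian kernel has *character group* $V$. Clifford theory gives
$$P(V\rtimes\Gamma)=\sum_{v\in V}|\Gamma:\Gamma_v|\,\big[|\Gamma:\Gamma_v|\big]\,P(\Gamma_v).\tag{1}$$

A *sign character* of $K$ is a linear character $\varepsilon$ with $\varepsilon^2=1$. Let $P_\varepsilon(K)$ be the part of $P(K)$ coming from the $\chi$ with $\chi\varepsilon=\chi$. For $\varepsilon\ne1$ these are the characters that split on $\ker\varepsilon$, so
$$2P(\ker\varepsilon)=P(K)+(x^{-1}-1)P_\varepsilon(K).\tag{2}$$

A **coin** is a rational function $P_\varepsilon(K)/P(K)$ with $K$ solvable. The constants $0$ and $1$ are coins, and direct products show that a product of coins is a coin. Let $\mathcal R$ be the ring of integer combinations of coins, and put $\Sigma^*=\Sigma\cap\mathcal R^\times$.

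The first lemma extends the familiar rank formula for the character degrees of groups of class two (compare [10]).

**Lemma 1.** *Let $(K_i,\varepsilon_i)$, $i\in I$, be finitely many pairs defining coins $p_i$. Let $\omega(\lambda)$ be an alternating $I\times I$ matrix over $\mathbb F_2$ depending linearly on $\lambda\in\mathbb F_2^d$. Delete each index $i$ independently with formal probability $p_i$, and let $r(\lambda)$ be half the rank of the remaining matrix. Then*
$$T=\sum_\lambda\mathbb E\big[x^{r(\lambda)}\big]\in\Sigma.$$
*Call an index $e$ **free** if $K_e=C_2$ and $\varepsilon_e\ne1$, so that $p_e=0$. For $e$ free, let $T_e$ be the part of $T$ from those outcomes in which deleting $e$ as well would lower $r(\lambda)$. Then $T_e/T$ is a coin.*

*Proof.* Write the $\varepsilon_i$ additively. Let $\tilde K$ be the central extension of $K=\prod K_i$ by the dual of $\mathbb F_2^d$ whose cocycle at $\lambda$ is $\sum_{i<j}\omega_{ij}(\lambda)\varepsilon_i(g)\varepsilon_j(h)$. The summand of $\mathbb C\tilde K$ belonging to $\lambda$ is generated by the algebras $\mathbb CK_i$, graded by $\varepsilon_i$, with
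$$g_ig_j=(-1)^{\omega_{ij}\varepsilon_i(g_i)\varepsilon_j(g_j)}g_jg_i.$$
Split each $\mathbb CK_i$ into graded blocks, one for each set $\{\chi,\chi\varepsilon_i\}$, and choose one block for each $i$.

If $\chi\varepsilon_i=\chi$, the block is a matrix algebra graded by conjugation by an even element $u$ with $u^2=1$. Replacing each $g_j$ by $g_ju^{\omega_{ij}\varepsilon_j(g_j)}$ splits this block off as a tensor factor and preserves the other relations. If $\chi\varepsilon_i\neq\chi$, the block is $M_{\chi(1)}(\mathbb C)\otimes\mathbb C[t_i]/(t_i^2-1)$, with the first factor even and $t_i$ odd.

The remaining $t_i$ generate an algebra whose simple factors all have degree $2^{r(\lambda)}$. Hence $P(\tilde K)=P(K)T$.

The kernel of $\varepsilon_e$ in $\tilde K$ is the same construction on $I\setminus\{e\}$. Deleting one index lowers $r$ by at most one, so (2) gives $P_{\varepsilon_e}(\tilde K)=P(K)T_e$. ∎

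Put
$$w=\frac{x}{1+x},\qquad\gamma=1-2w=\frac{1-x}{1+x},\qquad\theta=\frac{x^2}{1+3x^2},\qquad\rho=\frac{x^4(1+x)}{1+3x^5}.$$

**Lemma 2.**

1. *If $p$ is a coin, then $1+\gamma p\in\Sigma$.*
2. *If $B\ge1$ is odd, then $1+Bx\in\Sigma$, and both $b=x/(1+Bx)$ and $Bb$ are coins. In particular, $w$ is a coin.*
3. *If $s$ is a sum of at most $2^h$ coins, then $\theta^hs$ is a coin.*
4. *If $\mu$ is a monomial divisible by $x$, then $N\mu/(1+N\mu)$ is a coin for arbitrarily large $N$.*

*Proof.* We write alternating matrices as exterior products of indices. The indices $f,f_i$ carry the coins $p,p_i$, and all other indices are free.

(1) Take $d=1$ and $\omega(1)=e\wedge f$. Then $T=(1+x)(1+\gamma p)$ and $T_e=x(1-p)$. The case $p=0$ gives $1+x\in\Sigma$.

(2) The dihedral group of order $4n$ has $P=4(1+(n-1)x)$ and gives the coin $(n-1)x/(1+(n-1)x)$. For $n=B+1$ this coin is $Bb$. Using the coin with $2n=B+1$ in (1) gives $T_e/T=b$.

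(3) Let $\lambda_1,\lambda_2,\lambda_3$ be the nonzero vectors of $\mathbb F_2^2$. Choose nonzero linear forms $\alpha_i,\beta_i$ with $\alpha_i(\lambda_i)=1$ and $\beta_i(\lambda_i)=0$. Put
$$A_i(u)=c\wedge(\alpha_iu+\beta_ig),$$
with new free indices $c,g$ at each use. For $\omega=A_1(e+f_1)+A_2(e+f_2)$, we have $r(\lambda)=2$ whenever $\lambda\ne0$. Deleting $e$ lowers $r$ exactly when $\lambda=\lambda_i$ and $f_i$ has been deleted, for $i=1$ or $2$. So $\theta(p_1+p_2)$ is a coin. Now iterate.

(4) Write $\mu=[n]$, and use the Frobenius groups $C_\ell\rtimes C_n$ for primes $\ell\equiv1\pmod n$. ∎

The next lemma allows negative signs.

**Lemma 3.** *There is a constant $c$ such that $1+\gamma\rho\theta^{c+h}\sum_{i=1}^n\pm p_i\in\Sigma^*$ for all coins $p_i$, all signs, and all $n\le2^h$.*

*Proof.* For $\lambda=(\lambda',\lambda'')\in\mathbb F_2^2$, let $\omega$ be the sum of the following four forms, on disjoint sets of indices:
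$$A_1(f_1),\qquad A_3(e'),\qquad e\wedge(\lambda'c_0+\lambda''c_1),$$
$$c_2\wedge(\alpha_2f_2+\beta_2g_2)+c_3\wedge(\alpha_2f_3+\beta_2g_3)+\alpha_2\,c_2\wedge c_3.$$
For $\lambda\ne0$ their half-ranks are $1,1,1,2$, with two exceptions. The first drops by one at $\lambda_1$ if $f_1$ is deleted. The last drops by one at $\lambda_2$ if at least one of $f_2,f_3$ is deleted. With $s=p_1+p_2+p_3-p_2p_3$, we get
$$T=(1+3x^5)(1+\gamma\rho s),\qquad T_e=T-1,\qquad T_{e'}=x^5.$$
Thus $1/T$ and $x^5/T$ lie in $\mathcal R$.

Taking $s=0$ shows that $D=1+3x^5\in\Sigma$ and that $1/D,\,x^5/D\in\mathcal R$. Expanding the numerator of $x^4(1+x)^5/\big(D(1+x)^5\big)$ shows that $x^4/D\in\mathcal R$, so $\rho\in\mathcal R$. Consequently
$$1+\gamma\rho(p_1+p_2+p_3-p_2p_3)\in\Sigma^*.\tag{3}$$

Write $2\gamma\rho=u-u'$, where $u,u'$ are sums of $N$ coins each, and choose $c$ with $2^c\ge2N+1$. Given coins $p,p'$, put
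$$a=\theta^cp,\quad a'=\theta^cp',\quad A=ua+u'a',\quad A'=u'a+ua',\quad q=a'+A'.$$
By Lemma 2(3), $q$, $A'$ and $a+qA$ are coins. Since $A-A'=2\gamma\rho(a-a')$,
$$\big(1+\gamma\rho(a-a')\big)(1+2\gamma\rho q)=1+\gamma\rho\big((a+qA)+A'+q-A'q\big).$$
By (3), the right side and the second factor on the left lie in $\Sigma^*$. So $1+\gamma\rho\theta^c(p-p')\in\Sigma^*$. Finally, apply Lemma 2(3) to the positive and the negative terms of the given sum. ∎

## 3. Elements near 1

For an integer polynomial $s$, let $|s|$ be the sum of the absolute values of its coefficients.

**Lemma 4.** *Fix an odd $B\ge3$, put $b=x/(1+Bx)$, and fix coins $u_1,\dots,u_r$ that include $w,b,Bb$. For all sufficiently large $J$,*
$$1+\gamma\sum_{j=J}^{J^3}b^js_j(u_1,\dots,u_r)\in\Sigma^*$$
*whenever the $s_j$ are integer polynomials with $\deg s_j\le2j$ and $|s_j|\le(B/2)^j$.*

*Proof.* We have
$$b^2=\theta\big((1-Bb)^2+3b^2\big),\qquad b^4=\rho\big((1-Bb)^4(1-w)+3b^4w\big).$$
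The two brackets are polynomials in the $u_i$ of norms $7$ and $35$. Put $h=\lfloor\sqrt J\rfloor$ and $k=4+2(c+h)$. The sum in the statement then equals $\rho\theta^{c+h}\sum_jb^{j-k}s_j'$, where $\deg s_j'=O(j)$ and, for large $J$,
$$|s_j'|\le35\cdot7^{c+h}(B/2)^j<B^{j-k}.$$

Expand the coefficients of $s'_j$ in base $B$. For $i\le j-k$, the function $B^ib^{j-k}=(Bb)^ib^{j-k-i}$ is a coin. Hence $\sum_jb^{j-k}s_j'$ is a signed sum of coins, and their number is bounded by a polynomial in $J$. For large $J$ this number is at most $2^h$, so Lemma 3 applies. ∎

The next proof is a quantitative version of the Witt factorization of a power series.

**Lemma 5.** *Let $B\ge3$ be odd, let $b=x/(1+Bx)$, and let $s$ be a signed sum of at most $B/100$ coins. Then $1+\gamma bs\in\Sigma^*$.*

*Proof.* Regard $b$ as an indeterminate $t$. Regard the coins in $s$, together with $w,b,Bb$, as further indeterminates $u_1,\dots,u_r$, with $\gamma=1-2u_1$. Consider the series $g=\gamma\sum_{j\ge1}t^js_j$ with $s_j\in\mathbb Z[u_1,\dots,u_r]$ of degree less than $2j$, and put
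$$N(g)=3\sum_j|s_j|(10/B)^j.$$
The series $1+g$ form a group. Since $|\gamma|=3$, we have $N(gg')\le N(g)N(g')$.

Start with $F_1=1+\gamma ts$. Suppose inductively that
$$F_j=1+\gamma t^js_j+O(t^{j+1}),\qquad\delta=N(F_j-1)\le\tfrac13.$$
Let $J_0$ be the threshold in Lemma 4. If $j\ge J_0$, put $E_j=1+\gamma t^js_j$. If $j<J_0$, write $s_j=\sum n_mm$ as a combination of monomials and put $E_j=\prod_m(1+\gamma t^jm)^{n_m}$. In both cases $E_j$ evaluates to an element of $\Sigma$, by Lemma 4 or by Lemma 2(1).

With $\eta=N(\gamma t^js_j)\le\delta$, geometric series give
$$1+N(E_j^{\pm1}-1)\le\frac1{1-\eta},\qquad N(E_j-1-\gamma t^js_j)\le\frac{\eta^2}{1-\eta}\le\frac\eta2.$$
The first bound also holds for each subproduct of $E_j$. Therefore $F_{j+1}=F_j/E_j$ satisfies
$$N(F_{j+1}-1)\le\frac{\delta-\eta/2}{1-\eta}\le\delta,$$
and the induction continues.

Write $F_J=\Phi/\Psi$. Here $\Psi$ is the product of the factors with positive exponent in $E_1,\dots,E_{J-1}$, and $\Phi$ is $F_1$ times the inverses of the other factors. Let $\Omega$ be the truncation of $1/\Psi$ below degree $J$ in $t$.

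The polynomials $\Phi\Omega$ and $\Psi\Omega$ are congruent to $1$ modulo $t^J$ and have degree $O(J^2)$ in $t$. Moreover, $N(\Phi\Omega-1)$ and $N(\Psi\Omega-1)$ are at most $(3/2)^{2J}$. For large $J$, Lemma 4 shows that both polynomials evaluate into $\Sigma^*$. Hence $1+\gamma bs\in\Sigma$. It is a unit of $\mathcal R$ because it divides the unit $\Phi\Omega$. ∎

## 4. A criterion, and Theorem B

Call a place $\varphi:\mathbb Q(x,y,z)\to\mathbb C\cup\{\infty\}$ *bounded* if $|\varphi(p)|\le1$ for every coin $p$. For such a place,
$$\varphi(\mu)\in[0,\infty]\quad\text{for every monomial $\mu$ divisible by $x$.}\tag{4}$$
Otherwise some $\varphi(\mu)^j$ has negative real part, and Lemma 2(4), applied to $\mu^j$, gives a coin of modulus greater than $1$.

The following argument is modelled on Gelfand's proof of Wiener's lemma.

**Proposition 6.** *Let $m\in w\mathcal R$. If $\varphi(1+\gamma m)>0$ for every bounded place $\varphi$, then $1+\gamma m\in\Sigma^*$.*

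*Proof.* On $\mathbb Q\mathcal R$, let $\|g\|$ be the infimum of $\sum|\lambda_i|$ over all expressions $g=\sum\lambda_ip_i$ with $\lambda_i\in\mathbb Q$ and coins $p_i$. This is submultiplicative. It is a norm because it dominates the supremum over $x,y,z>0$. Let $\mathcal B$ be the completion, a commutative real Banach algebra.

*Step 1: if $n\in w\mathcal R$ and $\|n\|<1/100$, then $1+\gamma n\in\Sigma^*$.*

Write $n=wg=\sum\lambda_ip_i$ with $g\in\mathcal R$ and $\sum|\lambda_i|<1/100$. Let $B-1$ be a large even multiple of the denominators of the $\lambda_i$. Since $w=b(1+(B-1)w)$, we have
$$n=b\big(g+(B-1)n\big).$$
For large $B$ the bracket is a signed sum of at most $B/100$ coins, so Lemma 5 applies.

*Step 2: the closure $\mathcal I$ of $w\mathcal R$ is an ideal of $\mathcal B$.*

Let $n=wg$ with $g\in\mathcal R$, and let $\lambda\in\mathbb Q$. We have $(1-Bb)n=b(1-w)g$ and $\|b\|\le1/B$. So $Bbn\to n$ as $B\to\infty$, and hence $\lfloor\lambda B\rfloor bn\to\lambda n$. Thus $\mathcal I$ contains $w\mathbb Q\mathcal R$.

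*Step 3: a path from $0$ to $m$.*

The restriction to $\mathbb Q\mathcal R$ of any continuous homomorphism $\mathcal B\to\mathbb C$ extends to a place, by Chevalley's extension theorem, and this place is bounded. By Gelfand's invertibility criterion, $1+\tau\gamma m$ is therefore invertible in $\mathcal B$ for $0\le\tau\le1$.

Define $n*n'=n+n'+\gamma nn'$. Then $n(\tau)=-\tau m/(1+\tau\gamma m)$ is a continuous path in $\mathcal I$ with $(\tau m)*n(\tau)=0$. Take a fine partition of $[0,1]$, and approximate the values of $\tau m$ and $n(\tau)$ by elements of $w\mathcal R$. This gives $m_0=0,m_1,\dots,m_k=m$ and $n_0,\dots,n_{k-1}$ in $w\mathcal R$ with
$$\|m_i*n_i\|<1/100,\qquad\|m_{i+1}*n_i\|<1/100.$$
By Step 1, each quotient $(1+\gamma m_{i+1})/(1+\gamma m_i)$ lies in $\Sigma^*$. Their product is $1+\gamma m$. ∎

Let $\mathcal A$ be the ring of fractions $E/F$, where $E,F\in\mathbb Z[x]$, $\deg E\le\deg F$, $F(0)=1$, and $F$ has no positive root.

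**Corollary 7.** *Every $F\in\mathbb Z[x]$ with $F(0)=1$ and no positive root lies in $\Sigma$. Moreover, $\mathcal A\subseteq\mathcal R$.*

*Proof.* After multiplying by $1+x$, we may assume that $d=\deg F\ge1$ and $F(1)=B+1$ with $B$ odd. By Lemma 2(2), $\mathcal R$ contains every element of $\mathcal A$ whose denominator is a product of powers of $1+x$, $1+3x$ and $1+Bx$. The function
$$\tilde F=\frac{F\cdot(1+3x)^{d-1}}{(1+Bx)(1+x)^{2d-2}}$$
is finite and positive on $[0,\infty]$, and equals $1$ at $x=0$ and at $x=1$. So $\tilde F\in1+\gamma w\mathcal R$. By (4) and Proposition 6, $\tilde F\in\Sigma^*$. It follows that $F\in\Sigma$, and that $x^i/F\in\tilde F^{-1}\mathcal R=\mathcal R$ for $0\le i\le d$. ∎

Everything so far holds verbatim, in the single variable $x$, for groups whose degrees are powers of $2$. For such a group $K$, substituting $x=2^{-s-2}$ in $P(K)$ gives $\zeta_K(s)$. To obtain Theorem B, apply Corollary 7 to $F(16x)$. The converse holds because zeta functions are positive for real $s$.

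## 5. Gluing two models

Let $L$ be the $\mathbb Q$-span of $1,y,z,yz$. For $F\in L[x]$ we use two expansions:
$$F=\sum_jF_jx^j=\sum_{\mu\in\{1,y,z,yz\}}F^\mu(x)\,\mu.$$

A **model** is a polynomial $C=P(H)/n\in L[x]$, where $H$ is solvable and $n$ is a positive integer, together with a set of nontrivial sign characters $\varepsilon$ of $H$. Writing $C_\varepsilon=P_\varepsilon(H)/n$ and $d_\mu=\deg C^\mu$, we require:

- **(M1)** $d_1<\min(d_y,d_z)$ and $d_y+d_z<d_1+d_{yz}$.
- **(M2)** For each $\mu\ne1$, some $C_\varepsilon$ is divisible by $\mu$ and has $\deg C_\varepsilon^\mu=d_\mu$.
- **(M3)** $C$ and all $C_\varepsilon$ lie in $\Lambda_C[x]$, where $\Lambda_C\subset L$ is the additive group generated by $C_0$ and the $(C_\varepsilon)_1$.

A polynomial $F\in\Lambda_C[x]$ with nonnegative coefficients is **adapted** to $C$ if $F_0=C_0$, $F_1-C_1\in\mathbb ZC_0$, and $\deg F^\mu-d_\mu$ is independent of $\mu$.

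**Proposition 8.** *Let $F,F'$ be adapted to models $C,C'$. If $FF'/(CC')$ is constant on $x=1$, then $FF'\in\Sigma$.*

*Proof.* Choose $\alpha$ of the form $(1+ax+kx^i)/(1+a'x+k'x^{i'})$, with positive integer parameters and $i,i'\ge2$, so that
$$\alpha F\equiv C\pmod{x^2},\qquad\deg(\alpha F^\mu)=d_\mu.$$
These conditions fix only $a-a'$ and $i-i'$, so $\alpha(1)$ can be any positive rational. Choose $\alpha'$ in the same way for $F'$, arranging that $\Theta=\alpha\alpha'FF'/(CC')$ equals $1$ on $x=1$. By Corollary 7, $\alpha,\alpha'\in\Sigma$. It therefore suffices to verify the hypotheses of Proposition 6 for $\Theta$.

Let $\mathcal M\subseteq\mathcal R$ be the $\mathcal A$-module generated by $1$ and the coins $C_\varepsilon/C$. Define $\mathcal M'$ similarly.

*Step 1: the function $g=(\alpha F-C)/(wC)$ lies in $\mathcal M$.*

Let $\mathcal O$ be obtained from $\mathbb Z[x]$ by inverting the polynomials with constant term $1$. Each $C_\varepsilon$ is divisible by $x$. By (M3) and Nakayama's lemma, $xC$ and the $C_\varepsilon$ generate the $\mathcal O$-module $x\Lambda_C\otimes\mathcal O$, which contains $gC$. Clearing denominators gives $a_1\in\mathcal A$ with $a_1(0)=1$ and $a_1g\in\mathcal M$.

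Next, $C$ and the three polynomials in (M2) form a triangular basis of $L\otimes\mathbb Q(x)$. After division of the $\mu$-coordinate by $x^{d_\mu}$, all entries are regular on $(0,\infty]$ and the diagonal entries are positive there. So the coordinates of $gC$ in this basis are regular on $(0,\infty]$. Clearing denominators gives $a_2\in\mathcal A$ with no zero on $(0,\infty]$ and $a_2g\in\mathcal M$.

Since $a_1^2+wa_2^2$ is a unit of $\mathcal A$, we get $g\in\mathcal M$. The same argument applies to $F'$. Hence $\Theta=1+wm$ with $m\in\mathcal M\mathcal M'$.

*Step 2: $m/\gamma\in\mathcal R$.*

The triangular bases remain bases at $x=1$, and $m$ vanishes on $x=1$. So $CC'm/\gamma$ is a combination of products of two basis elements, with coefficients in $\mathbb Q(x)$ regular at $1$. Hence $am/\gamma\in\mathcal M\mathcal M'$ for some $a\in\mathcal A$ with $a(1)\ne0$.

Evaluation at $1$ identifies $\mathcal A/\gamma\mathcal A$ with the field $\mathbb Q$. Thus $1=ua+u'\gamma$ with $u,u'\in\mathcal A$, and $m/\gamma=u(am/\gamma)+u'm\in\mathcal R$. So $\Theta\in1+\gamma w\mathcal R$.

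*Step 3: $\varphi(\Theta)>0$ for every bounded place $\varphi$.*

If $\varphi(x)=0$, then $\varphi(\Theta)=1$. Otherwise $\varphi(x)\in(0,\infty]$. Put $t_\mu=x^{d_\mu}\mu$. Both $C$ and $\alpha F$ are combinations of the $t_\mu$ whose coefficients have finite positive values under $\varphi$.

Choose $t_*$ of least valuation among the $t_\mu$. By (M1), $t_1t_{yz}/(t_yt_z)$ is a positive power of $x$. So if $t_y$ and $t_z$ both have least valuation, then so does $t_1$, and in that case we take $t_*=t_1$. Now (4) and (M1) give $\varphi(t_\mu/t_*)\in[0,\infty)$ for all $\mu$. Hence $\varphi(\alpha F/C)\in(0,\infty)$, and likewise for $\alpha'F'/C'$. ∎

## 6. The nonsolvable group

**Notation.** Let $D_n(\ell)=\mathbb F_\ell^n/\langle(1,\dots,1)\rangle$, a module for any permutation group of degree $n$. For a module $X$ of odd order, put
$$X\langle k\rangle=X\otimes\mathbb Z[t]/(t^{2^{k-1}}+1).$$
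An additional cyclic group of order $2^k$ acts on $X\langle k\rangle$ through $t$, freely on the nonzero vectors.

We use two coordinate systems on $L$.

- $\langle a_0,a_1,a_2,a_3\rangle$ means $a_0+9a_1y+25a_2z+225a_3yz$. Let $\Lambda$ be the lattice on which all $a_i$ are integers.
- $(v_0,v_1,v_2,v_3)$ means the element with these values at $(y,z)=(0,0),(1,0),(0,1),(1,1)$.

**The group $R$.** The faithful irreducible character of degree $4$ of $\mathrm{SL}_2(5)$ is rational and invariant under automorphisms. It gives a $4$-dimensional module $S$ over $\mathbb F_7$. An outer automorphism of order $2$ is induced by a matrix whose square is scalar, and we may scale this square to $\pm1$. Adjoining this matrix gives a group $R\le\mathrm{GL}(S)$ with $R/\{\pm1\}\cong S_5$. Its degrees are $1,1,4,4,5,5,6$ and $4,4,4,6,6$.

The group $R$ acts on five points, and on six points through $S_5\cong\mathrm{PGL}_2(5)$. Inducing a character of degree $2$ from $\mathrm{SL}_2(5)$ gives a rational character of $R$. For each prime $\ell\ne2,5$, its reduction is afforded by a $4$-dimensional $\mathbb F_\ell R$-module $N_\ell$.

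**The group $G$.** The integers
$$\ell_1=934\,561,\qquad\ell_2=177\,247\,471,\qquad\ell_3=199\,144\,469\,341$$
are primes congruent to $1$ modulo $15$. Let $\Gamma=R\times\langle e_1\rangle\times\langle e_2\rangle\times C_{2^{11}}$, with each $e_i$ of order $2$. Let $V=U\oplus V_1\oplus V_2\oplus V_3$, where
$$U=D_6(2),\qquad V_1=(\mathbb Z/135)^6,\qquad V_2=D_6(\ell_1)\oplus D_5(19),$$
$$V_3=S\oplus N_3^2\oplus N_{41}\oplus N_{\ell_2}\oplus N_{\ell_3}\oplus N_{31}\langle11\rangle.$$
Here $R$ permutes the coordinates of $V_1$. The element $e_i$ acts as $-1$ on $V_i$ and trivially elsewhere, and $C_{2^{11}}$ acts only on the last summand. Put
$$G=V\rtimes\Gamma,\qquad f=P(G)/|\Gamma:\Gamma'|\in L[x].$$

**Lemma 9.**

1. *$f_0=\langle1,0,1,2\rangle$, and $f_1\equiv\langle0,22,26,60\rangle$ modulo the subgroup generated by $f_0$ and $\langle0,0,0,8\rangle$.*
2. *$f_j\in4\Lambda$ for $j\ge2$.*
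3. *The integers $k_1=\deg f^y-\deg f^1$, $k_2=\deg f^z-\deg f^1$ and $k_3=\deg f^{yz}-\deg f^1-k_1-k_2$ are all at least $2$.*
4. *$f|_{x=1}$ is proportional to*
$$\big(1,\ \ 25\ell_2,\ \ 16\cdot81\cdot41\ell_3,\ \ 2^83^{24}5^6\cdot31\cdot41\,\ell_2\ell_3\,n_*\big),$$
*where $n_*$ is a product of odd prime powers congruent to $1$ modulo $15$.*

*Proof.* (1) The nonzero orbits on $U$ have lengths $6,15,10$, with stabilizers $F_{20}$, $D_8$, $S_3\times S_2$ in $S_5$. The preimages of these stabilizers in $R$ have polynomials $8+32x^2$, $4+12x$, $4+20x$. For the last two, note that lifts of disjoint transpositions anticommute, since their product has order $4$. By (1),
$$\tfrac12P(U\rtimes R)=1+40x^2+25z+54xy+144xy(1+4x^2)+450yz(1+3x)+200xz(1+5x).$$
This contributes $\langle1,0,1,2\rangle$ to $f_0$ and $\langle0,22,8,6\rangle$ to $f_1$.

A vector with nonzero $V_3$-component has orbit length divisible by $8$. A vector with nonzero components in both $V_1$ and $V_2$ has orbit length divisible by $4$. The remaining contributions to $f_1$ therefore come from orbits of nonzero $v\in V_i$, $i=1$ or $2$, whose stabilizer in $R\times\langle e_i\rangle$ projects isomorphically onto a subgroup $R_0\le R$ of odd index $d$.

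Summed over all $U$-components, such an orbit contributes $d^2[d]\,P(U\rtimes R_0)|_{x=0}$. This equals
$$2f_0\quad(d=1),\qquad\langle0,0,2,6\rangle\quad(d=5),\qquad\langle0,0,0,8\rangle\quad(d=15).$$
If $d=5$, then $v$ is fixed by $\mathrm{SL}_2(3)$. In $V_1$ all such vectors are fixed by $R$. In $V_2$ they form a line over $\mathbb F_{19}$, which gives nine orbits. Finally, $\langle0,22,8,6\rangle+9\langle0,0,2,6\rangle=\langle0,22,26,60\rangle$.

(2) The linear characters of $\Gamma$ form a $2$-group acting on $\operatorname{Irr}(G)$ by multiplication. The orbit of $\chi$ contributes $\chi(1)^2[\chi(1)]/s$ to $f$, where $s$ is the order of its stabilizer. If $\chi$ arises from $\sigma\in\operatorname{Irr}(\Gamma_v)$, then $s$ divides $|\Gamma:\Gamma_v|\sigma(1)^2$. This settles the case $4\mid|\Gamma:\Gamma_v|$.

Otherwise $\Gamma_v$ contains $C_{2^{11}}$ and one of the $e_i$. These are central, so any linear character stabilizing $\chi$ is trivial on them. Then $s\mid4$, while $16\mid\chi(1)^2$ when $j\ge2$.

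(3) Characters of $2$-power degree lie over vectors fixed by $\mathrm{SL}_2(5)$. These are the constant vectors of $V_1$, so $\deg f^1=3$.

Choose nonzero components in $U$, $V_1$ and $D_6(\ell_1)$ fixed by $F_{20}$, and a character of degree $4$ of their stabilizer. This gives $\deg f^y\ge5$. Nonzero components in $V_1$, $V_2$ and $S$ fixed by a subgroup of order $3$ give $\deg f^z\ge5$.

No element of order $3$ or $5$ fixes a nonzero vector of $N_{31}\langle11\rangle$. Hence $\deg f^y,\deg f^z\le6$ and $\deg f^{yz}\ge11$.

(4) By (2), $f|_{x=1}$ is proportional to $P(V\rtimes\mathrm{SL}_2(5))|_{x=1}$. Let $u,a,b,c$ be the numbers of vectors fixed by $\mathrm{SL}_2(5)$, $C_5$, $C_3$, $\mathrm{SL}_2(3)$ respectively.

Every proper subgroup containing $C_5$ normalizes it. Every proper subgroup containing $C_3$ normalizes it, except for the five copies of $\mathrm{SL}_2(3)$, each of which contains four of the ten subgroups of order $3$. A normal abelian Sylow $p$-subgroup forces all degrees to be prime to $p$. So by (1), the values at $(y,z)=(1,0)$ and $(0,1)$ are
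$$95u+720(a-u),\qquad66u+375(c-u)+1200\big(b-u-2(c-u)\big).$$
The full vector of values is therefore
$$\big(41u,\ \ 720a-625u,\ \ 1200b-2025c+891u,\ \ 120|V|\big).\tag{5}$$
The fixed-point numbers of the summands are as follows.

| module | $u$ | $a$ | $b$ | $c$ | order |
|---|---|---|---|---|---|
| $U$ | $1$ | $2$ | $2$ | $1$ | $2^5$ |
| $V_1$ | $135$ | $135^2$ | $135^2$ | $135$ | $135^6$ |
| $D_6(\ell_1)$ | $1$ | $\ell_1$ | $\ell_1$ | $1$ | $\ell_1^5$ |
| $D_5(19)$ | $1$ | $1$ | $19^2$ | $19$ | $19^4$ |
| $S$ | $1$ | $1$ | $7^2$ | $1$ | $7^4$ |
| $N_3$ | $1$ | $1$ | $9$ | $1$ | $3^4$ |
| $N_\ell$, $\ell>5$ | $1$ | $1$ | $1$ | $1$ | $\ell^4$ |

For $N_3$, an element of order $3$ is a nontrivial unipotent on each of the two $2$-dimensional summands over $\mathbb F_9$. The table gives
$$a/u=270\ell_1,\qquad b/u=270\cdot1197^2\ell_1,\qquad c/u=19.\tag{6}$$
Now substitute (6) into (5), divide by $41u$, and use
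$$7776\,\ell_1-25=41\,\ell_2,\qquad250\cdot1197^2\,\ell_1-29=41^2\ell_3.\tag{7}$$
We obtain the stated vector, with $n_*=7^4\cdot19^4\cdot41^2\cdot31^{4095}\,\ell_1^5\ell_2^3\ell_3^3$. ∎

## 7. A model matching $f$ at $x=0$

Let
$$Q=\langle q_1,\dots,q_5\rangle\times C_{2^{k_1}}\times C_{2^{k_2}}\times C_{2^{k_3}},\qquad\langle q_1,\dots,q_5\rangle\cong C_4^5.$$
Let $\varepsilon_i$ be the sign character of the factor $\langle q_i\rangle$. Form $C_{15}\rtimes Q$, where $q_1$ acts faithfully on $C_5$, $q_2$ inverts $C_3$, and all other actions are trivial. This group maps onto $F_{20}\times S_3$, so it acts on the modules $D_5(\ell)$ and $D_3(\ell)$.

Let $W$ be the direct sum of the following modules:

- $W_0=D_5(2)\oplus\big(D_5(2)\otimes D_3(2)\big)$;
- $D_3(3)\otimes\varepsilon_3$, $\ D_3(11)\otimes\varepsilon_4$ and $D_5(7)\otimes\varepsilon_5$;
- $\mathbb F_5^5$, on which $q_i$ multiplies the $i$-th coordinate by $2$;
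- $D_3(\ell_2)\langle k_1\rangle$, $\ D_5(41)\langle k_2\rangle$ and $\big(D_5(31)\otimes D_3(31)\big)^N\langle k_3\rangle$, using the last three factors of $Q$ in order;
- $\mathbb Z/n$, on which $Q$ acts through either $\varepsilon_2$ or $\varepsilon_1\varepsilon_2$.

Here $n$ is odd, and $N\ge1$ will be chosen in Section 8. Put $H=W\rtimes(C_{15}\rtimes Q)$ and $C=P(H)/|Q|$. We use all nontrivial sign characters of $Q$.

**Lemma 10.** *For a suitable choice of the last summand, independent of $N$, the polynomial $C$ is a model and $f$ is adapted to it.*

*Proof.* The irreducible characters $\psi$ of $W\rtimes C_{15}$ correspond to $C_{15}$-orbits of pairs consisting of a vector and a linear character of its stabilizer. These orbits have odd length, so $Q_\psi$ fixes a pair in the orbit. The corresponding linear character extends trivially over $Q_\psi$, so $\psi$ extends to its inertia group. Hence
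$$C=\sum_\psi\psi(1)^2[\psi(1)]\,\big[|Q:Q_\psi|\big],$$
and $C_\varepsilon$ is the subsum over $Q_\psi\le\ker\varepsilon$. Grouping the terms into $Q$-orbits shows that the coefficients of $x^j$ in $C$ and in $C_\varepsilon$ lie in $2^j\Lambda$.

The summand $\mathbb F_5^5$ has a regular orbit for $C_4^5$. Considering the three summands of the form $X\langle k_i\rangle$, we therefore get
$$d_1=10,\qquad d_y=10+k_1,\qquad d_z=10+k_2,\qquad d_{yz}=10+k_1+k_2+k_3.$$
This proves (M1) and the degree condition on $f$. The sign characters of the last three factors of $Q$ give (M2).

It remains to compute the coefficients of $x^0$ and $x^1$. For $Q_0\le Q$, let $\nu(Q_0)$ be the sum of $\psi(1)^2[\psi(1)]$ over the $Q_0$-invariant $\psi$. Then
$$C_0=\nu(Q),\qquad(C_\varepsilon)_1=\nu(\ker\varepsilon)-C_0,\qquad C_1=\sum_{\varepsilon\ne1}(C_\varepsilon)_1.$$

If $Q_0$ centralizes no nontrivial element of $C_{15}$, then the invariant $\psi$ correspond to the vectors of $W^{Q_0}$, and $\psi(1)$ is the length of the vector's $C_{15}$-orbit. This covers $Q$ and every $\ker\varepsilon$ except $\ker\varepsilon_2$.

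The two summands of $W_0$ are the regular modules for $C_4$ and for $C_4\times C_2$, the Sylow $2$-subgroups of $F_{20}$ and of $F_{20}\times S_3$. It follows that $C_0=\langle1,0,1,2\rangle=f_0$. For $n=1$, the nonzero $(C_\varepsilon)_1$ are:

| $\varepsilon$ | $(C_\varepsilon)_1$ |
|---|---|
| $\varepsilon_1$ | $\langle0,0,2,10\rangle$ |
| $\varepsilon_1\varepsilon_2$ | $\langle0,0,0,4\rangle$ |
| $\varepsilon_2$ | $2C_0-\langle0,0,0,4\rangle$ |
| $\varepsilon_3$ | $\langle0,2,0,6\rangle$ |
| $\varepsilon_2\varepsilon_3$ | $2C_0$ |
| $\varepsilon_4$ and $\varepsilon_2\varepsilon_4$ | $\langle0,10,0,30\rangle$ each |
| $\varepsilon_5$ and $\varepsilon_1\varepsilon_5$ | $\langle0,0,12,12\rangle$ each |

In the first two rows, the fixed spaces in the summands of $W_0$ have orders $4,4$ and $2,4$ respectively. In the third row they have orders $2,4$, and $C_3$ is centralized. Two of the eight fixed vectors then carry three characters each, and the other six form two orbits. So $\nu=\langle3,0,3,2\rangle$.

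In the remaining rows, the fixed space is $W_0^Q$ plus a line in $D_3(3)$, $D_3(11)$ or $D_5(7)$. In $D_3(3)$, the line fixed by $C_3$ is the $(-1)$-eigenspace of a transposition, which accounts for the fifth row.

Adding the entries gives $C_1\equiv\langle0,22,26,100\rangle$ modulo $\mathbb ZC_0$. For general $n$, the last summand multiplies $\nu(\ker\varepsilon_2)$ or $\nu(\ker\varepsilon_1\varepsilon_2)$ by $n$ and changes no other entry. Modulo $\mathbb ZC_0$, this adds $\mp(n-1)\langle0,0,0,4\rangle$ to $C_1$, which can be any multiple of $\langle0,0,0,8\rangle$. Since $100\equiv60\pmod8$, Lemma 9(1) lets us arrange that $f_1-C_1\in\mathbb ZC_0$.

One of the second and third rows is unchanged. So $\Lambda_C$ contains $C_0$, $\langle0,0,0,4\rangle$, $\langle0,0,2,10\rangle$ and $\langle0,2,0,6\rangle$, and hence contains $4\Lambda$. This proves (M3). By Lemma 9(2), it also gives $f\in\Lambda_C[x]$. ∎

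## 8. A model matching $f$ at $x=1$

Let $\circ$ denote coordinatewise multiplication of value vectors in $L$, extended linearly to $L[x]$. Its identity is $1=(1,1,1,1)$. For a finite $C_{15}$-module $X$, put
$$\mathbf m(X)=\sum_{v\in X}\big[|C_{15}v|\big]=\big(|X^{C_{15}}|,\,|X^{C_5}|,\,|X^{C_3}|,\,|X|\big).$$
By (1) and (2), $C|_{x=1}$ is proportional to $\mathbf m(W)$.

Suppose $C_{15}\times C_2^r$ acts on $X_1\oplus\dots\oplus X_r$, where the $i$-th factor $C_2$ acts only on $X_i$ and has fixed submodule $X_i^0$ there. By (1), the polynomial of the semidirect product is
$$15\cdot2^r\ \prod_i{}^{\!\circ}\ \big((1-x)\mathbf m(X_i^0)+x\,\mathbf m(X_i)\big).\tag{8}$$
Write $E(g)=1-x+xg$. For $X$ of odd order, inversion on $X$ gives the factor $E(\mathbf m(X))$. For any $k\ge1$, inversion on $X\oplus\mathbb Z/2k$ gives $2E(k\,\mathbf m(X))$.

Put $M=(1,1,16,16)\circ(1,1,1,16)$. This is the vector $\mathbf m$ of a sum of two copies of $\mathbb F_{16}$, on which $C_{15}$ acts with orders $5$ and $15$. Also put
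$$h_1=(1,\ell_2,1,\ell_2),\qquad h_2=(1,1,41,41),\qquad h_3=(1,1,1,31),$$
$$g_1=(1,25,1,5^6),\qquad g_2=(1,1,81\ell_3,3^{24}\ell_3),\qquad g_3=(1,1,1,n_*).$$

Each $h_i$ and $g_i$ equals $\mathbf m(X)$ for some $X$ of odd order. For $g_1$ take $\mathbb Z[\zeta_{15}]/\mathfrak p^3$, and for $g_2$ take $\mathbb Z[\zeta_{15}]/\mathfrak q^6\oplus\mathbb F_{\ell_3}$. Here $\mathfrak p$ and $\mathfrak q$ are the primes above $5$ and $3$, of norms $25$ and $81$, and $C_{15}$ acts on $\mathbb F_{\ell_3}$ with order $5$. The others are sums of finite fields on which $C_{15}$ acts by roots of unity. Lemma 9(4) says that
$$f|_{x=1}\ \text{ is proportional to }\ M\circ h_1\circ h_2\circ h_3\circ g_1\circ g_2\circ g_3.\tag{9}$$

As a $C_{15}$-module, $W$ is the direct sum of $W_0$, three modules with vectors $h_1,h_2,h_3$, and a module $X$ of odd order. Since $\mathbf m(W_0)=M\circ(1,1,1,16)$,
$$\mathbf m(W)=M\circ h_1\circ h_2\circ h_3\circ g_0,\qquad\text{where }g_0=\mathbf m(X)\circ(1,1,1,16).\tag{10}$$

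Write $g_0=r_0+r_1g_1+r_2g_2+r_3g_3$ with $r_i\in\mathbb Q$. The second and third coordinates of $g_0$ exceed the first, so $r_1,r_2>0$. Increasing $N$ increases only the fourth coordinate. Fix $N$ so large that $r_3>0$.

Let $\Lambda_0$ be the additive group generated by $1,h_1,h_2,h_3$. It has finite index in the lattice of integer value vectors. It is closed under $\circ$, because it contains $(0,0,0,30)$ and $30\mid\ell_2-1$. Choose $n_0$ so that $n_0$ and $n_i=n_0r_i$ for $i=1,2,3$ are integers greater than $1$, with every $n_ig_i\in\Lambda_0$. Define
$$C'=M\circ E(h_1)\circ E(h_2)\circ E(h_3)\circ E(n_1g_1)\circ E(n_2g_2)\circ E(n_3g_3),$$
$$F'=M\circ E(h_1)\circ E(h_2)\circ E(h_3)\circ E(n_0g_0).$$

By (8), each of these is the polynomial of a solvable group divided by a positive integer. For $F'$, use the module $X\oplus\mathbb Z/2n_0\oplus\mathbb F_{16}^2$, with the involution inverting the first two summands and swapping the two faithful copies of $\mathbb F_{16}$. It contributes $2(1,1,1,16)\circ E(n_0g_0)$, which supplies the second factor of $M$ as well. In particular, $F'\in\Sigma$.

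**Lemma 11.** *The polynomial $C'$ is a model, and $F'$ is adapted to it.*

*Proof.* Use the six sign characters belonging to the six factors $E(\cdot)$ of $C'$. The polynomial $C'_\varepsilon$ is obtained by replacing the corresponding factor $E(g)$ by $x(g-1)$.

Hence $\Lambda_{C'}=M\circ\Lambda_0$. Since $\Lambda_0$ is closed under $\circ$, (M3) holds and $F'\in\Lambda_{C'}[x]$.

The degrees $d_1,d_y,d_z,d_{yz}$ are $3,4,4,6$ for $C'$ and $1,2,2,4$ for $F'$. This gives (M1) and the degree condition. The characters belonging to $h_1,h_2,h_3$ give (M2).

Finally, $F'_0=C'_0=M$. The element $n_0g_0-\sum_{i=1}^3n_ig_i=n_0r_0$ is a constant in $\Lambda_0$, hence an integer. So $F'_1-C'_1\in\mathbb ZM$. ∎

**Proof of Theorem A.** By Lemmas 10 and 11, $f$ is adapted to $C$ and $F'$ is adapted to $C'$. On $x=1$, equation (9) shows that $f$ is proportional to $C'$, and equation (10) shows that $F'$ is proportional to $C$. Proposition 8 gives $fF'\in\Sigma$. Since $F'\in\Sigma$, we conclude that $P(G)\in\Sigma$.

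Thus there are solvable groups $A$ and $B$ with $P(G\times A)=P(B)$, that is,
$$\mathbb C[G\times A]\cong\mathbb CB.$$
The group $B$ is solvable, while $G\times A$ has $A_5$ as its only nonabelian composition factor. ∎
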